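# Global well-posedness and unconditional uniqueness for the many-body Maxwell–Pauli equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ quantum particles with spin in $\mathbb R^3$, interacting through Coulomb forces and through the classical electromagnetic field that they generate. For arbitrary masses, charges and magnetic moments we prove local well-posedness in the energy space, with uniqueness among all finite-energy weak solutions. The solutions are global whenever the system is strictly energetically stable. This covers all atoms and molecules with static nuclei at the physical values of the constants, the one-electron atom with any subcritical nuclear charge, and all spinless systems.

## 1. Introduction

### 1.1. The equations

The wave function $\psi(t)$ maps $\mathbb R^{3N}$ to $\mathfrak S=\mathbb C^{d_1}\otimes\dots\otimes\mathbb C^{d_N}$. The vector potential $A(t):\mathbb R^3\to\mathbb R^3$ is divergence free, and $B=\operatorname{curl}A$. Fix $\kappa_j>0$, $q_j\in\mathbb R$, and triples $S_j$ of Hermitian matrices acting on the $j$-th factor of $\mathfrak S$. Put

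$$H(A)=\sum_{j=1}^N\Big[\kappa_j\big(-i\nabla_j-q_jA(x_j)\big)^2-S_j\cdot B(x_j)\Big]+V,$$

$$V=\sum_{j<k}\frac{c_{jk}}{|x_j-x_k|}+\sum_{j,m}\frac{c'_{jm}}{|x_j-y_m|}.$$

The coefficients are real, and the $y_m$ are finitely many distinct fixed points. Let $\langle u,v\rangle_j$ be the inner product over spin and over all variables except $x_j$, antilinear in $u$. It is a function on $\mathbb R^3$. The system is

$$i\partial_t\psi=H(A)\psi,\qquad \Box A=\mathbb PJ,\tag{MP}$$

$$J=\sum_j\Big[2\kappa_jq_j\operatorname{Re}\langle\psi,(-i\nabla_j-q_jA)\psi\rangle_j+\operatorname{curl}\langle\psi,S_j\psi\rangle_j\Big],$$

where $\Box=\partial_t^2-\Delta$ and $\mathbb P$ is the Helmholtz projection. The energy is

$$E=(\psi,H(A)\psi)+\tfrac12\|B\|_2^2+\tfrac12\|\partial_tA\|_2^2 .$$

The choice $S_j=\kappa_jq_j\boldsymbol\sigma_j$, with $\boldsymbol\sigma$ the Pauli matrices, gives the many-body **Maxwell–Pauli** equations. The choice $S_j=0$ gives the many-body **Maxwell–Schrödinger** equations. Other systems of units reduce to (MP) by rescaling $t$ and $A$.

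We write $\Phi=(\psi,A,\partial_tA)$ and use the spaces

$$X=H^1\times H^1\times L^2,\qquad X_-=L^2\times H^{1/2}\times H^{-1/2},\qquad X_+=H^2\times H^{3/2}\times H^{1/2},$$

with divergence-free fields. A *finite-energy solution* is a distributional solution with $\Phi\in L^\infty_{\rm loc}X$. By the equations it is weakly continuous in $X$, so its initial value is defined.

### 1.2. Previous results

For one particle without spin (with a Hartree term in place of $V$), Guo, Nakamitsu and Strauss [GNS] constructed global weak solutions. Nakamura and Wada [NW] obtained global regular solutions. Bejenaru and Tataru [BT] proved global well-posedness in $X$, their rough solutions being the unique limits of regular ones.

Much less is known with spin or with several particles.

* **Many particles, no spin.** Petersen [P] proved local existence and uniqueness in $X_+$. He stated local existence for the Maxwell–Pauli system as an open problem, even for one particle.
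* **With spin.** Kieffer [K1] constructed global finite-energy weak solutions for electrons and static nuclei if $\alpha\le0.06$ and $Z\alpha^2\le0.041$. Here $\alpha$ is the fine structure constant and $Z$ is the largest nuclear charge. For the one-electron atom he needs only $Z<Z_c$, where $Z_c$ is the critical charge of Fröhlich, Lieb and Loss [FLL]. His compactness argument does not give uniqueness, continuous dependence or conservation of energy.
* **Elliptic approximations of Maxwell's equations.** Germain, Mauser and Möller [GMM] proved local well-posedness for the one-body Pauli–Darwin and Pauli–Poisswell models.

In [K2, Chapter 1] Kieffer asks whether energetic stability of matter leads to *dynamic stability*, meaning global well-posedness. In particular, he asks whether the one-electron atom is globally well posed for $Z<Z_c$. To my knowledge, no well-posedness theorem for (MP) with spin was known, even for $N=1$ and $V=0$.

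### 1.3. Results

**Theorem 1.** *Let $N$ and all the coefficients be arbitrary.*

1. *For every $\Phi_0\in X$ there is a finite-energy solution on $[-T,T]$ with $\Phi(0)=\Phi_0$. The time $T>0$ depends only on a bound for $\|\Phi_0\|_X$.*
2. *Any two finite-energy solutions on a compact interval $I\ni0$ satisfy*
$$\sup_I\|\Phi^{(1)}-\Phi^{(2)}\|_{X_-}\le C\|\Phi^{(1)}(0)-\Phi^{(2)}(0)\|_{X_-},$$
*where $C$ depends only on $|I|$ and their $L^\infty X$ norms. In particular, finite-energy solutions are unique.*
3. *Every finite-energy solution is continuous in $X$ and conserves $\|\psi\|_2$ and $E$. If $\Phi$ exists on a compact interval $I\ni 0$ and $\Phi_k(0)\to\Phi(0)$ in $X$, then $\Phi_k$ exists on $I$ for large $k$, and $\Phi_k\to\Phi$ in $C(I;X)$.*
4. *If $\Phi_0\in X_+$, then $\Phi$ is continuous in $X_+$ throughout its lifespan.*
5. *The lifespan can have a finite endpoint only if $\|\nabla_{t,x}A(t)\|_2$ is unbounded near that endpoint.*

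By uniqueness, any symmetry or antisymmetry of $\psi_0$ under exchange of identical particles is preserved.

**Theorem 2.** *The solution is global if, for some $\eta<1$,*

$$\inf\Big\{(\psi,H(A)\psi)+\frac\eta2\|B\|_2^2\Big\}>-\infty.\tag{S}$$

*The infimum is over divergence-free $A\in H^1$ and over $\psi\in H^1$ with the same $L^2$ norm and exchange symmetry as $\psi_0$. In particular, (MP) is globally well posed in $X$ in each of the following cases:*

* *(a) the many-body Maxwell–Schrödinger system, with arbitrary masses and charges;*
* *(b) the Maxwell–Pauli system with $V\ge0$;*
* *(c) the Maxwell–Pauli system for any number of electrons and static nuclei, with $\psi_0$ normalized and antisymmetric, if $\alpha<0.06$ and $Z\alpha^2<0.041$;*
* *(d) the one-electron atom, with $\psi_0$ normalized, for every $Z<Z_c$.*

For $\alpha=1/137$, case (c) allows $Z\le769$. Case (d) answers Kieffer's question, and Theorem 1(1) and (4) solve Petersen's problem. Theorem 1 also shows that all the weak solutions of [K1] are unique, continuous in $X$, and conserve energy. We do not decide whether blow-up occurs when (S) fails.

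### 1.4. Method

The key idea comes from [BT]. During a time $\lambda^{-1}$, a Schrödinger wave of frequency $\lambda$ crosses a unit cube, while the Maxwell field at frequencies $\lesssim\lambda$ is essentially static. One proves sharp estimates on such space-time boxes. One then sums them, using finite speed of propagation for the field and local smoothing for the particle. We also take from [BT] the space $X_-$ and the use of a magnetic resolvent. Frequency-dependent time intervals appear earlier in [KoT, NW].

The estimates of [BT] do not cover pair interactions, and the spin terms lose one derivative more than their spinless counterparts. We use four further steps.

* A pointwise inequality removes the other $N-1$ particles from the short-time estimates (Lemma 3.1). No parametrix is needed.
* Local smoothing follows from a self-improving Morawetz estimate. A normal form in the sense of [Sh] handles $S\cdot B$. Strichartz estimates in relative coordinates, as in [Y], handle the Coulomb commutator (Section 5).
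* The spin density satisfies a Schrödinger equation in which $V$ cancels. This equation recovers the derivative lost in the spin current (Section 6).
* A resolvent in the other particles' variables gives a dispersive gain for the difference of two solutions (Section 6).

## 2. Preliminaries

### 2.1. The Hamiltonian

Let $H_0=-\sum\kappa_j\Delta_j$. The Hölder, Sobolev and Hardy inequalities give $\|(H(A)-H_0)u\|_2\lesssim\|u\|_{H^{7/4}}$, uniformly for $A$ bounded in $H^1$. They also show that $H(A):H^2\to L^2$ depends continuously on $A\in H^1$. Hence $H(A)$ is self-adjoint on $H^2$ and maps $H^1$ to $H^{-1}$. For large $\Lambda$ and $0\le s\le 2$,

$$(u,H(A)u)\ge c\|u\|_{H^1}^2-C\|u\|_2^2,\qquad \|(H(A)+\Lambda^2)^{-1}\|_{L^2\to H^s}\lesssim\Lambda^{s-2}.\tag{2.1}$$

Call $u$ *admissible* if $u\in L^\infty H^1(\mathbb R^{3N})$ and $\partial_tu\in L^\infty H^{-1}(\mathbb R^{3N})$. Inner products of admissible functions can be differentiated by the product rule. In particular, finite-energy solutions conserve $\|\psi\|_2$.

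The map $(\psi,A)(t)\mapsto(\bar\psi,-A)(-t)$ takes (MP) to the same system with $-\bar S_j$ in place of $S_j$. It therefore suffices to prove estimates forward in time.

Let $\Gamma_n=1_{|\nabla|\le n}$ and $\Gamma_\infty=1$. We also use the truncated systems

$$i\partial_t\psi=H(A)\psi,\qquad\Box A=\Gamma_n\mathbb PJ,\qquad A=\Gamma_nA.\tag{MP$_n$}$$

**Standing assumption through Section 5.** The triple $\Phi$ solves (MP$_n$) on $[0,T]$ for some $n\le\infty$, with $T\le1$ and $\|\Phi\|_{L^\infty X}\le\rho$. Implicit constants may depend on $\rho$ and on the coefficients, but not on $T$ or $n$. A bound by $\lambda^{a+}$ means a bound by $C_\varepsilon\lambda^{a+\varepsilon}$ for every $\varepsilon>0$.

### 2.2. One particle at a time

Fix $j$. Every estimate below holds for each $j$. Write $x=x_j=(x^1,x^2,x^3)$ and drop the index $j$ from $\kappa,q,S,\nabla,\Delta$ and $\langle\cdot,\cdot\rangle$.

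We regard wave functions as functions of $x$ with values in $\mathcal H=L^2(\mathbb R^{3N-3};\mathfrak S)$. Thus $|u(x)|$ is the $\mathcal H$ norm and $L^r=L^r(\mathbb R^3;\mathcal H)$. Round brackets denote the full inner product or the $H^1$–$H^{-1}$ pairing.

Let $H'(t)$ be the sum of the terms of $H(A(t))$ that do not involve particle $j$. It acts on $\mathcal H$ and satisfies (2.1). Let $U$ be the sum of the Coulomb terms that involve $x_j$. Define

$$L=i\partial_t+\kappa\Delta-H',\qquad W=2i\kappa q\,A\cdot\nabla+Y,\qquad Y=\kappa q^2|A|^2-S\cdot B.$$

Then

$$L\psi=W\psi+U\psi,\qquad \|Y\|_{L^\infty L^2}+\|U\psi\|_{L^\infty L^2}+\|W\psi\|_{L^\infty L^{3/2}}\lesssim1.\tag{2.2}$$

The letters $\lambda,\mu,\nu,K$ denote dyadic numbers $\ge1$. Let $P_{\le\lambda}$ be a smooth radial Fourier cutoff in $x$, equal to $1$ on $|\xi|\le\lambda$ and to $0$ on $|\xi|\ge2\lambda$. Put $P_1=P_{\le1}$, $P_\lambda=P_{\le\lambda}-P_{\le\lambda/2}$ and $u_\lambda=P_\lambda u$. These operators commute with $L$. A function *has frequency $\lambda$* if its Fourier transform in $x$ is supported where $\langle\xi\rangle\sim\lambda$.

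### 2.3. Free estimates

Let $L_a^{\infty,2}$ denote $L^\infty$ in $x^a$ with values in $L^2$ of $t$ and the other two coordinates. If $f$ has frequency $\lambda$ and $u=e^{i\kappa t\Delta}f$, then on $|t|\le1$

$$\|u\|_{L^2_tL^6_x}+\lambda^{1/4}\|u\|_{L^4_xL^2_t}+\lambda^{-1/2}\sum_{a=1}^3\|\partial_au\|_{L_a^{\infty,2}}\lesssim\|f\|_2.\tag{2.3}$$

The first bound is the endpoint Strichartz estimate [KT]. The second follows from Plancherel's theorem in $t$, Minkowski's inequality, and the Stein–Tomas estimate $\|(g\,d\sigma_r)^\vee\|_4\lesssim r^{1/4}\|g\|_{L^2(\sigma_r)}$ for the sphere of radius $r$ [Ste]. For $\lambda\sim1$ one uses Bernstein's inequality instead. The third is the one-dimensional smoothing estimate [KPV]. All exponents are at least $2$, so (2.3) extends to $\mathcal H$-valued $f$.

For $w$ of frequency $\mu$, the energy and Strichartz [Str] estimates for the wave equation give

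$$\|w\|_{L^\infty L^2}+\mu^{-1}\|\partial_tw\|_{L^\infty L^2}+\mu^{-1/2}\|w\|_{L^4L^4}\lesssim e_\mu(w),\tag{2.4}$$

where

$$e_\mu(w)=\|w(0)\|_2+\mu^{-1}\|\partial_tw(0)\|_2+\mu^{-1}\|\Box w\|_{L^1L^2}.$$

### 2.4. Localized norms

Let $Q$ range over the unit lattice cubes in $\mathbb R^3$, and let $p\in\{2,\infty\}$. The norm in $\ell^pL^qL^r$ is the $\ell^p_Q$ norm of $\|u\|_{L^q(0,T;L^r(Q))}$.

Cut $[0,T]$ at the points $T-k/\lambda$, $k\in\mathbb N$, to obtain a partition $\mathcal I_\lambda$. These partitions are nested. Every interval has length $\lambda^{-1}$, except that the first may be shorter. For $u$ of frequency $\lambda$, define

$$\|u\|_{I,Q}=\lambda^{1/2}\|u\|_{L^2_{t,x}}+\|u\|_{L^2_tL^6_x}+\lambda^{1/4}\|u\|_{L^4_xL^2_t}+\lambda^{-1/2}\sum_a\|\partial_au\|_{L_a^{\infty,2}},$$

with all norms taken on $I\times Q$, and

$$\mathcal N_p(u)=\Big\|\Big(\sum_{I\in\mathcal I_\lambda}\|u\|_{I,Q}^2\Big)^{1/2}\Big\|_{\ell^p_Q}.$$

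For fields, define

$$\|g\|_{\mathcal W_\mu}^2=\sum_Q\sup_{|I|\le1/\mu}\|g\|^2_{L^2_xL^\infty_t(I\times Q)},\qquad \|g\|_{\mathcal G_\mu}=\|g\|_{\mathcal W_\mu}+\mu^{-1/2}\|g\|_{\ell^2L^4L^4}.$$

Note that $\|g\|_{\ell^2L^\infty L^2}\le\|g\|_{\mathcal W_\lambda}\lesssim\|g\|_{\mathcal W_\mu}$ when $\lambda\gtrsim\mu$.

Spatial translations change these norms by at most a fixed factor. Hence convolution with an $L^1$ kernel is bounded in each of them. Bernstein's inequalities hold in $\ell^pL^qL^r$, as one sees by splitting the kernel into unit cubes. In particular, for $u$ of frequency $\lambda$,

$$\|u\|_{\ell^pL^2L^\infty}\lesssim\lambda^{1/2}\mathcal N_p(u),\qquad \mathcal N_p(u)\lesssim\lambda\|u\|_{\ell^pL^2L^2}.\tag{2.5}$$

Let $\chi_Q$ be the lattice translates of a Schwartz function with small Fourier support, chosen so that $|\chi_Q|\ge1$ on $Q$. Apply (2.4) to $\chi_Qw$ and square-sum in $Q$. The commutator $[\Box,\chi_Q]w$ is controlled by (2.4) for $w$. Using also

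$$\sup_I|w|\le|w(t_0)|+\int_I|\partial_tw|\,dt\qquad(t_0\in I),\tag{2.6}$$

we obtain, for $w$ of frequency $\mu$,

$$\|w\|_{\mathcal G_\mu}+\mu^{-1}\|\partial_tw\|_{L^\infty L^2}\lesssim e_\mu(w).\tag{2.7}$$

## 3. Short-time estimates

**Lemma 3.1.** *If $u$ is admissible, has frequency $\lambda$, and $Lu\in L^2L^2$, then*

$$\mathcal N_p(u)\lesssim\|u(0)\|_2+\lambda^{1/2}\|u\|_{\ell^pL^2L^2}+\|u\|_{\ell^pL^2L^2}^{1/2}\|Lu\|_{\ell^pL^2L^2}^{1/2}.$$

*Proof.* Let $v=\chi_Qu$ and $F=Lv$. Fix $(t,x)$ and put $w(s)=(e^{i\kappa(t-s)\Delta}v(s))(x)\in\mathcal H$. Since $v$ has bounded frequency in $x$, we have $w\in L^\infty H^1(\mathbb R^{3N-3})$ and

$$i\partial_sw=H'(s)w+(e^{i\kappa(t-s)\Delta}F(s))(x).$$

The symmetric operator $H'$ drops out of $\partial_s|w|^2$. Thus, for $t_0,t\in I$ and any $c>0$,

$$\begin{aligned}|v(t,x)|^2\le{}&|e^{i\kappa(t-t_0)\Delta}v(t_0)|^2(x)\\&+\int_I\Big(c\,|e^{i\kappa(t-s)\Delta}v(s)|^2+c^{-1}|e^{i\kappa(t-s)\Delta}F(s)|^2\Big)(x)\,ds.\end{aligned}$$

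The same holds for $\partial_av$ and $\partial_aF$. Minkowski's inequality and (2.3) give

$$\|v\|_{I,\mathbb R^3}^2\lesssim\|v(t_0)\|_2^2+\int_I\big(c\|v\|_2^2+c^{-1}\|F\|_2^2\big)\,ds.$$

Take $t_0=0$ on the first interval and average over $t_0$ on the others. Summing and optimizing in $c$ yields

$$\sum_{I\in\mathcal I_\lambda}\|v\|_{I,\mathbb R^3}^2\lesssim\|v(0)\|_2^2+\lambda\|v\|_{L^2L^2}^2+\|v\|_{L^2L^2}\|F\|_{L^2L^2}.$$

Now $F=\chi_QLu+2\kappa\nabla\chi_Q\cdot\nabla u+\kappa(\Delta\chi_Q)u$. Bernstein's inequality gives

$$\|u\|_{I,Q}\lesssim\|v\|_{I,\mathbb R^3}+\|u\nabla\chi_Q\|_{L^2(I\times\mathbb R^3)}.$$

Take the $\ell^p_Q$ norm, using the decay of $\chi_Q$ and $\|\nabla u\|_{\ell^pL^2L^2}\lesssim\lambda\|u\|_{\ell^pL^2L^2}$. ∎

**Lemma 3.2.** *Let $u$ have frequency $\lambda$. If $g$ has frequency $\mu\lesssim\lambda$, then*

$$\|g\nabla u\|_{L^2L^2}\lesssim\mu\lambda^{1/2}\|g\|_{\mathcal W_\mu}\,\mathcal N_\infty(u),\tag{3.1}$$

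$$\|g\nabla u\|_{\ell^pL^2L^2}\lesssim\lambda^{1/2}\big(\mu\|g\|_{L^\infty L^2}+\|\partial_tg\|_{L^\infty L^2}\big)\mathcal N_p(u).\tag{3.2}$$

*If $v$ has frequency $\nu\le\lambda$ and $g$ is arbitrary, then*

$$\iint|g||u||v|\,dx\,dt\lesssim\nu^{-1/2}\|g\|_{\mathcal W_\lambda}\,\mathcal N_\infty(u)\,\mathcal N_2(v).\tag{3.3}$$

*Proof.* Put $k_\mu(x)=\mu^3\langle\mu x\rangle^{-20}$ and $g_I=\sup_{t\in I}|g|$. If $g$ has frequency $\mu$, then $g_I\lesssim k_\mu*g_I$. Let $x^\perp$ denote the two coordinates other than $x^a$. The $L^1_{x^a}L^2_{x^\perp}$ norm of $k_\mu$ is $O(\mu)$, so Young's inequality gives

$$\|g_I\|_{L^2_{x^a}L^\infty_{x^\perp}(Q)}\lesssim\mu\sum_{Q'}\langle\operatorname{dist}(Q,Q')\rangle^{-4}\|g_I\|_{L^2(Q')}.$$

By Hölder's inequality, $\|g\,\partial_au\|_{L^2(I\times Q)}$ is at most the left side times $\lambda^{1/2}\|u\|_{I,Q}$. Summation gives (3.1). Together with (2.6) it also gives (3.2).

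For (3.3), Hölder's inequality on each box and Cauchy–Schwarz bound the integral by

$$\lambda^{-1/4}\|g\|_{\mathcal W_\lambda}\,\mathcal N_\infty(u)\Big(\sum_Q\sum_{I\in\mathcal I_\lambda}\|\varrho_I\|_{L^2(Q)}\Big)^{1/2},\qquad\varrho_I=\int_I|v|^2dt.$$

An interval $I'\in\mathcal I_\nu$ contains at most $\lambda/\nu$ intervals $I\in\mathcal I_\lambda$. Since $\varrho_I\ge0$,

$$\sum_{I\subset I'}\|\varrho_I\|_{L^2(Q)}\le(\lambda/\nu)^{1/2}\|\varrho_{I'}\|_{L^2(Q)}.$$

The last factor in the preceding bound is therefore at most $(\lambda/\nu)^{1/4}\nu^{-1/4}\mathcal N_2(v)$. ∎

**Lemma 3.3.** *For all $\lambda,\nu$,*

$$\|P_\lambda(A\cdot\nabla\psi_\nu)\|_{\ell^pL^2L^2}\lesssim\lambda^{\frac12+}\min(1,\nu/\lambda)^{3/2}\,\mathcal N_p(\psi_\nu),$$

$$\|P_\lambda(Y\psi_\nu)\|_{\ell^pL^2L^2}\lesssim\min(\lambda,\nu)^{1/2}\,\mathcal N_p(\psi_\nu).$$

*Proof.* For $g\in L^\infty L^2$ and $u$ of frequency $\nu$ we have

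$$\|P_\lambda(gu)\|_{\ell^pL^2L^2}\lesssim\min(\lambda,\nu)^{1/2}\|g\|_{L^\infty L^2}\,\mathcal N_p(u).$$

Indeed, one can either use (2.5), or put the product in $L^{3/2}$ and apply Bernstein's inequality. This proves the second estimate.

It also proves the first when $\nu\not\sim\lambda$. In that case only frequencies $\sim\max(\lambda,\nu)$ of $A$ contribute, and $\|A_\mu\|_{L^\infty L^2}\lesssim\mu^{-1}$. When $\nu\sim\lambda$, sum (3.2) over the $O(\log2\lambda)$ pieces $A_\mu$ with $\mu\lesssim\lambda$. ∎

## 4. Dispersive bounds for finite-energy solutions

**Proposition 4.1.** *We have*

$$\mathcal N_2(\psi_\lambda)\lesssim\lambda^{-\frac12+},\qquad\|P_\lambda W\psi\|_{L^2L^2}+\|L\psi_\lambda\|_{L^2L^2}\lesssim\lambda^{0+}.\tag{4.1}$$

*Proof.* We know that $\|\psi_\lambda\|_{L^\infty L^2}\lesssim\lambda^{-1}$. By (2.2), $\|L\psi_\lambda\|_{L^2L^2}\lesssim\lambda^{1/2}$. Lemma 3.1 gives $\mathcal N_2(\psi_\lambda)\lesssim\lambda^{-1/4}$.

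Suppose that $\mathcal N_2(\psi_\nu)\lesssim\nu^{-\beta}$ for all $\nu$, where $0<\beta<\frac12$. Summing Lemma 3.3 gives $\|P_\lambda W\psi\|_{L^2L^2}\lesssim\lambda^{\frac12-\beta+}$. Lemma 3.1 then gives

$$\mathcal N_2(\psi_\lambda)\lesssim\lambda^{-\frac14-\frac\beta2+}.$$

Finitely many iterations bring $\beta$ as close to $\frac12$ as we wish. ∎

By Bernstein's inequality,

$$\|\psi_\lambda\|_{L^2L^\infty}\lesssim\lambda^{0+},\qquad\|\psi\|_{L^2L^r}\lesssim_r1\quad(2\le r<\infty).\tag{4.2}$$

The $j$-th term of $J$ is bounded pointwise by $C|\psi|(|\nabla\psi|+|A||\psi|)$, and the second factor is in $L^\infty L^2$. Thus $J\in L^2L^r$ for $\frac32\le r<2$, and $\|J_\mu\|_{L^2L^2}\lesssim\mu^{0+}$. By (2.7),

$$\|A_\mu\|_{\mathcal G_\mu}\lesssim\mu^{-1+}.\tag{4.3}$$

It follows that $A\in\ell^2L^\infty L^4$. Hence $|A|^2\in\ell^2L^\infty L^2$ and $\partial_t|A|^2\in\ell^2L^\infty L^{4/3}$. With (2.6) and Bernstein's inequality we get

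$$\|Y_\mu\|_{\mathcal W_\mu}\lesssim\mu^{0+},\qquad\|\partial_tY_\mu\|_{L^\infty L^2}\lesssim\mu.\tag{4.4}$$

## 5. Local smoothing

In this section we gain half a derivative over (4.1) on each unit cube. We may assume $\lambda\ge32$. Write

$$\psi_<=P_{\le\lambda/16}\psi,\qquad\psi_>=\psi-\psi_<,\qquad\tilde\psi=\sum_{\lambda/16<\nu\le16\lambda}\psi_\nu,$$

and define $A_<$ and $A_>$ in the same way.

For $a\in\{1,2,3\}$ and $c\in\mathbb R$, let $\theta=\tanh(x^a-c)$. Define the symmetric operators

$$\mathcal M=-i(2\theta\,\partial_a+\theta'),\qquad\mathcal T=P_\lambda\mathcal MP_\lambda.$$

Uniformly in $c$, the kernels of $\mathcal T$ and $[\mathcal T,\nabla]$ are $O(\lambda k_\lambda(x-\tilde x))$. Moreover $\mathcal T\psi=\mathcal T\tilde\psi$, and

$$|\mathcal T\psi|\lesssim\lambda\,k_\lambda*|\psi_\lambda|,\qquad|\nabla\psi_\nu|\lesssim\nu\,k_\nu*|\psi_\nu|.\tag{5.1}$$

These two bounds also hold pointwise in the other particles' variables.

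### 5.1. The Coulomb terms

**Lemma 5.1.** *We have*

$$\|P_\lambda(U\psi)\|_{L^2L^2}\lesssim\lambda^{-\frac12+},\qquad\int_0^T|\operatorname{Im}(\mathcal T\psi,U\psi)|\,dt\lesssim\lambda^{-1+}.$$

*Proof.* It suffices to take $U=|z|^{-1}$, where $z=x-y$ and $y$ is some $y_m$ or $x_k$. Let $L^r_*$ denote $L^r_z(\mathcal H)$ after the substitution $x=z+y$. Frequency in $x$ is the same as frequency in $z$. We claim that

$$\|\psi_\nu\|_{L^2L^6_*}\lesssim\nu^{-\frac12+}.\tag{5.2}$$

For $y=y_m$ this follows from (4.1). Let $y=x_k$. In relative and centre-of-mass coordinates, $H_0$ is the sum of $-(\kappa_j+\kappa_k)\Delta_z$ and an operator in the remaining variables. So (2.3) gives $\|e^{-itH_0}f\|_{L^2L^6_*}\lesssim\|f\|_2$ for $f$ of frequency $\nu$.

Let $\Pi_K$ be the Littlewood–Paley projections on $\mathbb R^{3N}$, and put $u=\Pi_K\psi_\nu$. This vanishes unless $K\gtrsim\nu$. Applying (4.1) to every particle, and Hardy's inequality to $V\psi$, we find

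$$\|u\|_{L^\infty L^2}\lesssim K^{-1},\qquad\|(i\partial_t-H_0)u\|_{L^2L^2}\lesssim K^{0+}.$$

On each $I\in\mathcal I_K$, Duhamel's formula gives

$$\|u\|_{L^2_IL^6_*}\lesssim K^{-1}+K^{-1/2}\|(i\partial_t-H_0)u\|_{L^2_IL^2}.$$

Square-summing in $I$ and then summing in $K$ proves (5.2).

By Bernstein's inequality and (5.1), we deduce

$$\|\psi_\nu\|_{L^2L^\infty_*}\lesssim\nu^{0+},\qquad\|\mathcal T\psi\|_{L^2L^6_*}\lesssim\lambda^{\frac12+}.$$

Split $U$ into the regions $|z|<\nu^{-1}$, $\nu^{-1}\le|z|\le1$ and $|z|>1$. Estimating it there in $L^2$, $L^3$ and $L^\infty$ respectively gives

$$\|U\psi_\nu\|_{L^2L^2}\lesssim\nu^{-\frac12+}.\tag{5.3}$$

A smooth piece $U_{\sim K}$ of $U$ with Fourier support in an annulus of radius $\sim K$ has the form $Kw(Kz)$, with $w$ a Schwartz function. Hence $\|U_{\sim K}\|_r\lesssim K^{1-3/r}$.

For the first assertion, (5.3) handles $\psi_>$. The contribution of $\psi_<$ is at most $C\|U_{\sim\lambda}\|_2\|\psi_<\|_{L^2L^\infty_*}\lesssim\lambda^{-\frac12+}$.

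For the second assertion, decompose $\psi$ in the factor $U\psi$. The low frequencies contribute at most

$$\|U_{\sim\lambda}\|_{6/5}\|\mathcal T\psi\|_{L^2L^6_*}\|\psi_<\|_{L^2L^\infty_*}\lesssim\lambda^{-1+}.$$

The high frequencies contribute at most

$$\sum_{\nu>16\lambda}\|U_{\sim\nu}\|_{3/2}\|\mathcal T\psi\|_{L^2L^6_*}\|\psi_\nu\|_{L^2L^6_*}\lesssim\lambda^{-1+}.$$

The remaining term is $2\operatorname{Im}(\mathcal T\tilde\psi,U\tilde\psi)=-i(\tilde\psi,[\mathcal T,U]\tilde\psi)$. Since

$$\Big|\frac1{|z|}-\frac1{|\tilde z|}\Big|\le\frac{|z-\tilde z|}{|z||\tilde z|},$$

the kernel bound for $\mathcal T$ bounds this term by $C\|U\tilde\psi\|_2^2$. Now use (5.3). ∎

### 5.2. The Morawetz argument

**Proposition 5.2.** *We have $\mathcal N_\infty(\psi_\lambda)\lesssim\lambda^{-1+}$.*

*Proof.* Suppose that $\mathcal N_\infty(\psi_\nu)\lesssim\nu^{-\beta}$ for all $\nu$, where $0<\beta<1$. By (4.1) this holds for $\beta<\frac12$. We shall prove

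$$\mathcal N_\infty(\psi_\lambda)\lesssim\lambda^{-\frac{1+3\beta}4+}.\tag{5.4}$$

The proposition then follows by iteration.

**Step 1: a normal form.** To remove the term $Y\psi_<$, set

$$\Theta=\kappa^{-1}\Delta^{-1}(P_{\le4\lambda}-P_{\le\lambda/8})Y,\qquad r=P_\lambda(\Theta\psi_<),\qquad u=\psi_\lambda-r.$$

The matrix $\Theta$ acts only on the $j$-th spin, so it commutes with $H'$. By (4.4),

$$\|\Theta\|_{\mathcal W_\lambda}\lesssim\lambda^{-2+},\qquad\|\Theta\|_{\ell^2L^\infty L^\infty}\lesssim\lambda^{-\frac12+},\qquad\|\partial_t\Theta\|_{L^\infty L^2}\lesssim\lambda^{-1}.$$

Thus $u$ is admissible. Using (4.2), (2.5) and $\|\psi_<\|_{L^\infty L^\infty}\lesssim\lambda^{1/2}$, we get

$$\|r\|_{L^2L^2}\lesssim\lambda^{-2+},\qquad\mathcal N_\infty(r)\lesssim\lambda^{-1+},\qquad\|u\|_{L^\infty L^2}\lesssim\lambda^{-1}.\tag{5.5}$$

By Fourier support, $P_\lambda(\kappa(\Delta\Theta)\psi_<)=P_\lambda(Y\psi_<)$. Hence $Lu=P_\lambda\mathcal F$, where

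$$\mathcal F=2i\kappa q\,A\cdot\nabla\psi+Y\psi_>-2\kappa\nabla\Theta\cdot\nabla\psi_<+U\psi-i(\partial_t\Theta)\psi_<-\Theta L\psi_<.$$

After applying $P_\lambda$, the last three terms are $O(\lambda^{-\frac12+})$ in $L^2L^2$, by Lemma 5.1, (4.2) and (4.1). For the first two terms use Lemma 3.3. For the third use

$$\|\nabla\Theta\cdot\nabla\psi_\nu\|_{\ell^pL^2L^2}\lesssim\lambda^{-1+}\nu^{3/2}\mathcal N_p(\psi_\nu).$$

The result is

$$\|Lu\|_{L^2L^2}\lesssim\lambda^{0+},\qquad\|Lu\|_{\ell^\infty L^2L^2}\lesssim\lambda^{\frac12-\beta+}.\tag{5.6}$$

**Step 2: the Morawetz identity.** Since $\mathcal M$ commutes with $H'$,

$$\frac d{dt}(u,\mathcal Mu)=4\kappa\int\theta'|\partial_au|^2dx-\kappa\int\theta'''|u|^2dx+2\operatorname{Im}(\mathcal Mu,Lu).$$

Integrate in time. The boundary terms and the $\theta'''$ term are $O(\lambda^{-1})$. By (5.5) and (5.6), $\int|(\mathcal Mr,Lu)|\,dt\lesssim\lambda^{-1+}$. Therefore

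$$\iint\theta'|\partial_au|^2\lesssim\lambda^{-1+}+\int_0^T|\operatorname{Im}(\mathcal T\psi,\mathcal F)|\,dt.\tag{5.7}$$

**Step 3: the last integral is $O(\lambda^{-\beta+})$.** Write $\vee$ for maximum and $\wedge$ for minimum. By (3.3), (4.1) and the hypothesis,

$$\iint|g||\psi_\nu||\psi_{\nu'}|\lesssim\|g\|_{\mathcal W_{\nu\vee\nu'}}(\nu\vee\nu')^{-\beta}(\nu\wedge\nu')^{-1+}.\tag{5.8}$$

This holds uniformly under separate spatial translations of the three factors, so it can be combined with (5.1). We treat the terms of $\mathcal F$ in turn.

*The term $Y\psi_\nu$, $\nu>\lambda/16$.* Only frequencies $\lesssim\nu$ of $Y$ contribute. By (4.4) and (5.8), the contribution is $O(\nu^{-\beta+})$. This sums to $O(\lambda^{-\beta+})$.

*The terms $A_>\cdot\nabla\psi_\nu$ and $\nabla\Theta\cdot\nabla\psi_\nu$.* Put $K=\lambda\vee\nu$. Only frequencies $\sim K$ of the coefficient contribute, and their $\mathcal W_K$ norm is $O(K^{-1+})$. The contribution is at most

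$$C\lambda\nu\,K^{-1+}K^{-\beta}(\lambda\wedge\nu)^{-1+}\lesssim K^{-\beta+}.$$

This also sums to $O(\lambda^{-\beta+})$.

*The term $iA_<\cdot\nabla\psi$.* We may replace $\psi$ by $\tilde\psi$. The operator $iA_<\cdot\nabla$ is symmetric because $\operatorname{div}A=0$. So the imaginary part is a constant multiple of

$$\big(\tilde\psi,\ [\mathcal T,A_<]\cdot\nabla\tilde\psi+A_<\cdot[\mathcal T,\nabla]\tilde\psi\big).$$

The kernel of $[\mathcal T,A_<]$ at $(x,x+h)$ is bounded by

$$C\lambda|h|k_\lambda(h)\int_0^1|\nabla A_<(x+sh)|\,ds,$$

and $\int\lambda|h|k_\lambda(h)\,dh\lesssim1$. By (4.3), $\|A_<\|_{\mathcal W_\lambda}+\|\nabla A_<\|_{\mathcal W_\lambda}\lesssim\lambda^{0+}$. Thus (5.8) bounds both commutator terms by $C\lambda\cdot\lambda^{-\beta}\lambda^{-1+}$.

*The remaining terms.* By Lemma 5.1, $U\psi$ contributes $O(\lambda^{-1+})$. So does $(\partial_t\Theta)\psi_<$, since $\|\mathcal T\psi\|_{L^\infty L^2}\lesssim1$. The last term contributes at most

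$$\|\mathcal T\psi\|_{\ell^\infty L^2L^2}\|\Theta\|_{\ell^2L^\infty L^\infty}\|L\psi_<\|_{L^2L^2}\lesssim\lambda^{\frac12-\beta}\lambda^{-\frac12+}.$$

**Step 4: conclusion.** Take the supremum over $a$ and $c$ in (5.7). This gives

$$\|u\|_{\ell^\infty L^2L^2}\lesssim\lambda^{-1}\|\nabla u\|_{\ell^\infty L^2L^2}\lesssim\lambda^{-1-\frac\beta2+}.$$

By Lemma 3.1 and (5.6),

$$\mathcal N_\infty(u)\lesssim\lambda^{-1}+\lambda^{-\frac{1+\beta}2+}+\lambda^{-\frac{1+3\beta}4+}.$$

Together with (5.5), this proves (5.4). ∎

### 5.3. The field energy

**Corollary 5.3.** *We have $\|\psi\|_{\ell^\infty L^2L^\infty}\lesssim1$ and*

$$\sup_{[0,T]}\|\nabla_{t,x}A\|_2\le\|\nabla_{t,x}A(0)\|_2+C(\rho)T^{1/2}.\tag{5.9}$$

*If $n=\infty$, then also $\|B\|_{\ell^2L^\infty L^2}\lesssim1$.*

*Proof.* The first bound follows from Proposition 5.2 and (2.5). Interpolating between $L^2$ and $L^6$ gives

$$\|\nabla\psi_\lambda\|_{\ell^\infty L^2L^4}\lesssim\lambda^{7/8}\mathcal N_\infty(\psi_\lambda),$$

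which is summable in $\lambda$. Hence the $j$-th term of $J$ has $\ell^2L^1L^2$ norm at most

$$C\|\psi\|_{\ell^2L^2L^4}\|\nabla\psi\|_{\ell^\infty L^2L^4}+CT\|A\|_{L^\infty L^6}\|\psi\|_{L^\infty L^6}^2\lesssim T^{1/2}.$$

The energy inequality on backward light cones gives, for any $w$,

$$\|\nabla_{t,x}w\|_{\ell^2L^\infty L^2}\lesssim\|\nabla_{t,x}w(0)\|_2+\|\Box w\|_{\ell^2L^1L^2}.$$

Write $A=A_{\rm free}+\Gamma_n\mathbb Pw$, where $\Box w=J$ with zero data. Since $\Gamma_n\mathbb P$ is a contraction on $L^2$, we obtain (5.9). For $n=\infty$ we have $B=\operatorname{curl}(A_{\rm free}+w)$, which gives the last claim. ∎

## 6. The difference of two solutions

Let $\Phi^{(1)},\Phi^{(2)}$ solve (MP) on $[0,T]$, with $T\le1$ and both $L^\infty X$ norms at most $\rho$. Put

$$\varphi=\psi^{(1)}-\psi^{(2)},\qquad b=A^{(1)}-A^{(2)},$$

$$d_\mu=\mu^{1/2}\|b_\mu\|_{\mathcal G_\mu}+\mu^{-1/2}\|\partial_tb_\mu\|_{L^\infty L^2},\qquad D=\|\varphi\|_{L^\infty L^2}+\Big(\sum_\mu d_\mu^2\Big)^{1/2}.$$

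By (4.3), $D$ is finite. Also $\|b\|_{L^\infty L^3}\lesssim\|b\|_{L^\infty H^{1/2}}\lesssim D$.

The operator $\delta H=H(A^{(1)})-H(A^{(2)})$ satisfies

$$(u,\delta H\,v)=\sum_j\int b\cdot\Big[2i\kappa_jq_j\langle u,\nabla_jv\rangle_j+\kappa_jq_j^2(A^{(1)}+A^{(2)})\langle u,v\rangle_j-\operatorname{curl}\langle u,S_jv\rangle_j\Big]dx.\tag{6.1}$$

The Hölder and Sobolev inequalities give two bounds, valid for any two potentials bounded in $H^1$:

$$|(u,\delta H\,v)|\lesssim\|b\|_3\|u\|_{H^1}\|v\|_{H^1},\tag{6.2}$$

$$|(u,\delta H\,v)|\lesssim\|b\|_2\big(\|u\|_{H^2}\|v\|_{H^1}+\|u\|_{H^1}\|v\|_{H^2}\big).\tag{6.3}$$

Let $(\psi,A)$ denote either solution, and let $F$ be $\delta H$ applied to the other wave function. Then

$$i\partial_t\varphi=H(A)\varphi+F,\qquad\|F\|_{L^\infty H^{-1}(\mathbb R^{3N})}\lesssim D.\tag{6.4}$$

For a constant matrix $\sigma$ acting on the $j$-th spin, consider the components of the following expressions:

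* Type I: $\langle\varphi,\sigma\nabla\psi\rangle$;
* Type II: $A^{(1)}\langle\varphi,\sigma\psi\rangle$, $A^{(2)}\langle\varphi,\sigma\psi\rangle$ and $b|\psi|^2$;
* Type III: $\nabla\langle\varphi,\sigma\psi\rangle$.

Call a *source* any finite linear combination of their real and imaginary parts, over all $j$ and both solutions, with coefficients depending only on the system.

The identity $\langle\psi,\nabla\varphi\rangle=\nabla\langle\psi,\varphi\rangle-\langle\nabla\psi,\varphi\rangle$ shows that $J^{(1)}-J^{(2)}$ is a vector of sources plus a gradient. Using $\mathbb P\nabla=0$, (6.1) and (6.4), we obtain

$$\Box b=\mathbb Pf,\qquad\frac d{dt}\|\varphi\|_2^2=\int b\cdot f'\,dx,\tag{6.5}$$

where the components of $f$ and $f'$ are sources.

Types I and II are $O(D)$ in $L^\infty L^1$, and $\langle\varphi,\sigma\psi\rangle$ is $O(D)$ in $L^\infty L^{3/2}$. So every source satisfies

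$$\|P_\mu f\|_{L^\infty L^2}\lesssim\mu^{3/2}D.\tag{6.6}$$

### 6.1. The structure of sources

**Proposition 6.1.** *Let $\delta=1/100$. For every source $f$ and all sufficiently large $\mu$, we can write $P_\mu f=f_1+\partial_tf_2$. Here $f_1,f_2$ have frequency $\mu$ and satisfy*

$$\Big|\iint gf_1\Big|\lesssim\mu^{\frac12-\delta}D\,\|g\|_{\mathcal G_\mu}\ \text{ for all }g,\qquad\|f_1\|_{L^2L^2}\lesssim\mu^{3/2}D,\tag{6.7}$$

$$\|f_2\|_{L^\infty L^2}\lesssim\mu^{-1/2}D,\qquad\|f_2\|_{L^2L^2}\lesssim\mu^{-7/8}D.\tag{6.8}$$

*Proof.* Moving $P_\mu$ onto $g$, we may assume that $g$ has frequency $\mu$ and $\|g\|_{\mathcal G_\mu}\le1$. By interpolation,

$$\|g\|_{L^2L^r}\lesssim\mu^{1-2/r}\qquad(2\le r\le4).\tag{6.9}$$

For Types I and II we take $f_2=0$. By (6.6), only the first bound in (6.7) needs proof.

**Type II.** By (4.2), $\psi\in L^2L^{24}$. Hence $A^{(i)}\langle\varphi,\sigma\psi\rangle$ is $O(D)$ in $L^2L^{24/17}$. Also $b|\psi|^2$ is $O(D)$ in $L^\infty L^{3/2}$. By (6.9), their pairings with $g$ are $O(\mu^{5/12}D)$.

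**Type I.** Choose a dyadic $K\sim\mu^{33/32}$. By (3.1) and Proposition 5.2, the frequencies $\lambda>K$ of $\psi$ contribute at most

$$CD\sum_{\lambda>K}\|g\nabla\psi_\lambda\|_{L^2L^2}\lesssim\mu K^{-\frac12+}D\lesssim\mu^{\frac{31}{64}+}D.$$

It remains to estimate $\iint g\langle\varphi,w\rangle$, where $w=\sigma\partial_aP_{\le K}\psi$.

Lemma 3.1 does not apply directly to $\varphi$, because $F$ is rough in the other particles' variables. We therefore smooth in those variables. Set

$$\Lambda=K^{15/8},\qquad R(t)=\Lambda^2(H'(t)+\Lambda^2)^{-1}.$$

This operator is self-adjoint on $\mathcal H$. By (2.1) and duality, in Sobolev spaces on $\mathbb R^{3N-3}$,

$$\|R\|_{L^2\to H^s}\lesssim\Lambda^s\ \ (0\le s\le2),\qquad\|R\|_{H^{-1}\to L^2}\lesssim\Lambda,\qquad\|1-R\|_{H^1\to L^2}\lesssim\Lambda^{-1}.$$

We have $R(t)-R(s)=-\Lambda^{-2}R(t)(H'(t)-H'(s))R(s)$ and $\|A(t)-A(s)\|_2\lesssim|t-s|$. So (6.3) gives

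$$\|R(t)-R(s)\|_{L^2\to L^2}\lesssim\Lambda|t-s|.\tag{6.10}$$

Split $\langle\varphi,w\rangle=\langle\varphi,(1-R)w\rangle+\langle R\varphi,w\rangle$.

For the first part, $\|w\|_{L^\infty H^1(\mathbb R^{3N})}\lesssim K$. Bernstein's inequality gives

$$\|(1-R)w\|_{L^\infty L^4}\lesssim K^{7/4}\Lambda^{-1}=K^{-1/8}.$$

By (6.9), this part contributes $O(\mu^{3/8}D)$.

In the second part, only the pieces $v=P_\nu R\varphi$ with $\nu\lesssim K$ contribute. They are admissible. Since $R$ commutes with $H'$ and $\Delta$, (6.4) and (6.10) give

$$Lv=P_\nu R(W\varphi+U\varphi+F)+e,\qquad\|e\|_{L^\infty L^2}\lesssim\Lambda D.$$

We have $A\cdot\nabla\varphi=\operatorname{div}(A\varphi)$, with $A\varphi=O(D)$ in $L^{3/2}$, and $Y\varphi=O(D)$ in $L^1$. Thus $\|P_\nu W\varphi\|_2\lesssim\nu^{3/2}D$. The dual Hardy inequality gives $\|P_\nu U\varphi\|_2\lesssim\nu D$. Finally, $\|P_\nu RF\|_2\lesssim(\nu+\Lambda)D$.

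Hence $\|Lv\|_{L^2L^2}\lesssim\Lambda D$, and Lemma 3.1 gives $\mathcal N_2(v)\lesssim\Lambda^{1/2}D$. Interpolating with $\|v\|_{L^2L^2}\lesssim D$, we get

$$\|v\|_{\ell^2L^2L^3}\lesssim\Lambda^{1/4}D=K^{15/32}D.$$

By Proposition 5.2, $\|w\|_{\ell^\infty L^2L^6}\lesssim K^{0+}$. So the second part contributes at most

$$\sum_{\nu\lesssim K}\|g\|_{\ell^2L^\infty L^2}\|P_\nu R\varphi\|_{\ell^2L^2L^3}\|w\|_{\ell^\infty L^2L^6}\lesssim K^{\frac{15}{32}+}D\lesssim\mu^{\frac{495}{1024}+}D.$$

Since $\frac{495}{1024}<\frac{31}{64}<\frac12-\delta$, this settles Type I.

**Type III.** Let $s=\langle\varphi,\sigma\psi\rangle$. For a test function $G(x)$, differentiate $(\varphi,G\sigma\psi)$ in time using (6.4). The operators $H'$ and $U$ are symmetric and commute with $G\sigma$, so they cancel. Using

$$\langle\Delta\varphi,\sigma\psi\rangle-\langle\varphi,\sigma\Delta\psi\rangle=\Delta s-2\operatorname{div}\langle\varphi,\sigma\nabla\psi\rangle,$$

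we obtain the distributional identity

$$\kappa\Delta s=i\partial_ts+2\kappa\operatorname{div}\langle\varphi,\sigma\nabla\psi\rangle-2i\kappa q\operatorname{div}(As)+B\cdot\langle\varphi,[\sigma,S]\psi\rangle+\langle F,\sigma\psi\rangle.\tag{6.11}$$

The last term denotes the distribution $G\mapsto(F,G\sigma\psi)$.

Apply $\kappa^{-1}\partial_a\Delta^{-1}P_\mu$ to (6.11). Set $f_2=i\kappa^{-1}\partial_a\Delta^{-1}P_\mu s$, and let $f_1$ be the contribution of the last four terms. The function $s$ is $O(D)$ in $L^\infty L^{3/2}\cap L^2L^{24/13}$, so Bernstein's inequality gives (6.8).

The two divergence terms become order-zero multipliers at frequency $\mu$ applied to Types I and II. They satisfy (6.7) by the cases already proved.

For the last two terms, put $G=\partial_a\Delta^{-1}g$. Bernstein's inequality and (6.9) give

$$\|G\|_{\ell^2L^2L^\infty}\lesssim\mu^{-1/4}\|g\|_{\ell^2L^4L^4}\lesssim\mu^{1/4},\qquad\|\nabla G\|_{L^2L^3}\lesssim\mu^{1/3}.$$

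By Corollary 5.3,

$$\|B\cdot\langle\varphi,[\sigma,S]\psi\rangle\|_{\ell^2L^2L^1}\lesssim\|B\|_{\ell^2L^\infty L^2}\|\varphi\|_{L^\infty L^2}\|\psi\|_{\ell^\infty L^2L^\infty}\lesssim D.$$

At each time,

$$|(F,G\sigma\psi)|\lesssim D\big(\|G\|_\infty+\|\nabla G\|_3\big).$$

So both terms pair with $g$ to give $O(\mu^{1/3}D)$. The same two norms of $G$ are also $O(\mu^{1/2}\|g\|_{L^2L^2})$. By duality this gives the $L^2L^2$ bound in (6.7). ∎

### 6.2. Closing the estimate

**Proposition 6.2.** *There is $\gamma>0$ such that*

$$\sup_{t\le T}\big|\|\varphi(t)\|_2^2-\|\varphi(0)\|_2^2\big|\lesssim T^\gamma D^2.\tag{6.12}$$

*If $T$ is small in terms of $\rho$, then $D\lesssim\|\Phi^{(1)}(0)-\Phi^{(2)}(0)\|_{X_-}$.*

*Proof.* **The field.** Put $d_\mu^0=\mu^{1/2}\|b_\mu(0)\|_2+\mu^{-1/2}\|\partial_tb_\mu(0)\|_2$. We claim that

$$d_\mu\lesssim d_\mu^0+\min(T\mu,\mu^{-\delta/2})D.\tag{6.13}$$

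The bound with $T\mu$ follows from (2.7), (6.5) and (6.6). For the other bound we may take $\mu$ large and use Proposition 6.1. At frequency $\mu$, the operators $\mathbb P$ and $\mu|\nabla|^{-1}$ have uniformly integrable kernels.

The solution of $\Box w=\partial_tf_2$ with zero data is

$$w(t)=-\frac{\sin t|\nabla|}{|\nabla|}f_2(0)+\int_0^t\cos\big((t-s)|\nabla|\big)f_2(s)\,ds.$$

By (2.7) for free waves and (6.8), its contribution to $d_\mu$ is at most

$$C\mu^{-1/2}\|f_2\|_{L^\infty L^2}+C\mu^{1/2}\|f_2\|_{L^1L^2}\lesssim\mu^{-3/8}D.$$

The contribution of $f_1$ is at most $C\mu^{-1/2}\sum_\pm\|w_\pm\|_{\mathcal G_\mu}$, where $w_\pm(t)=\int_0^te^{\pm i(t-s)|\nabla|}f_1(s)\,ds$. Define $h$ by

$$1_{[0,T]}(s)\,e^{\mp is|\nabla|}f_1(s)=\int e^{is\tau}h(\tau)\,d\tau.$$

Then

$$w_\pm(t)=\int\frac{e^{it\tau}-1}{i\tau}\,e^{\pm it|\nabla|}h(\tau)\,d\tau.$$

Multiplication by bounded functions of $t$ is bounded on $\mathcal G_\mu$. So (2.7) gives $\|w_\pm\|_{\mathcal G_\mu}\lesssim\int\langle\tau\rangle^{-1}\|h(\tau)\|_2\,d\tau$.

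For dyadic $\Omega\ge1$, let $a_\Omega=\|h\|_{L^2(|\tau|\le\Omega;L^2)}$. Apply (6.7) with

$$\bar g=\int_{|\tau|\le\Omega}e^{it\tau}e^{\pm it|\nabla|}h(\tau)\,d\tau.$$

Here $\|g\|_{\mathcal G_\mu}\lesssim\Omega^{1/2}a_\Omega$ and $\iint gf_1=2\pi a_\Omega^2$. The two bounds in (6.7) therefore give

$$a_\Omega\lesssim\min\big(\Omega^{1/2}\mu^{\frac12-\delta},\mu^{3/2}\big)D.$$

Consequently

$$\|w_\pm\|_{\mathcal G_\mu}\lesssim\sum_\Omega\Omega^{-1/2}a_\Omega\lesssim\mu^{\frac12-\delta}(\log\mu)D.$$

This proves (6.13).

**The wave function.** Let $\tilde b_\mu=\sum_{\mu/2\le\nu\le2\mu}b_\nu$. By (6.5),

$$\|\varphi(t)\|_2^2-\|\varphi(0)\|_2^2=\sum_\mu\int_0^t\!\!\int\tilde b_\mu\cdot P_\mu f'\,dx\,ds.$$

By (6.6), each term is $O(T\mu D^2)$. For large $\mu$, write $P_\mu f'=f_1+\partial_tf_2$. Taking $g=1_{[0,t]}\tilde b_\mu$ in (6.7) bounds the $f_1$ term by $C\mu^{-\delta}D^2$. Integrating by parts in time and using (6.8) bounds the $f_2$ term by $C(\mu^{-1}+\mu^{-3/8})D^2$.

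Splitting at $\mu=T^{-1/2}$ shows that $\sum_\mu\min(T\mu,\mu^{-\delta/2})\lesssim T^\gamma$, with $\gamma=\delta/4$. This proves (6.12). Combining it with (6.13), we get

$$D^2\lesssim\|\Phi^{(1)}(0)-\Phi^{(2)}(0)\|_{X_-}^2+T^\gamma D^2.$$

Since $D<\infty$, the last term can be absorbed when $T$ is small. ∎

Iterating Proposition 6.2 over short time intervals proves **Theorem 1(2)**.

## 7. Proofs of the theorems

### 7.1. Compactness

For $n,m<\infty$, let (MP$_{n,m}$) be the system (MP$_n$) with $H(A)$ replaced by $\Pi H(A)\Pi$ and with $\psi=\Pi\psi$. Here $\Pi$ is the sharp cutoff to frequencies $\le m$ in $\mathbb R^{3N}$.

**Lemma 7.1.** *Let $I\ni0$ be compact. Let $\Phi_k$ be bounded in $L^\infty(I;X)$, with $\Phi_k(0)$ convergent in $X$. Suppose that the $\Phi_k$ solve (MP$_{n,m_k}$) with $m_k\to\infty$, or (MP$_{n_k}$) with $n_k\to\infty$, or (MP). Then, along a subsequence, there is a solution $\Phi$ of the limiting system such that, whenever $t_k\to t$,*

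$$\Phi_k(t_k)\rightharpoonup\Phi(t)\text{ in }X,\qquad E(\Phi(t))\le\liminf E(\Phi_k(t_k)).$$

*If moreover $E(\Phi_k(t_k))\to E(\Phi(t))$, then $\psi_k(t_k)$ converges strongly in $H^1$, and $\nabla_{t,x}A_k(t_k)$ converges strongly in $L^2$.*

*Proof.* The equations bound $\partial_t\Phi_k$ in $L^\infty(H^{-1}\times L^2\times H^{-1})$. The Arzelà–Ascoli theorem gives the weak convergence. By Rellich's theorem, $H(A_k)\psi_k\rightharpoonup H(A)\psi$ in $H^{-1}$ at each time. So $i\partial_t\psi=H(A)\psi$, and $\psi$ conserves its $L^2$ norm.

The $\psi_k$ also conserve their $L^2$ norms, and the data converge strongly. Hence $\psi_k(t_k)\to\psi(t)$ strongly in $L^2$. By interpolation it converges in $L^4(\mathbb R^3;\mathcal H)$ for every $j$. Since $A_k(t_k)$ is bounded in $L^4$ and converges in $L^4_{\rm loc}$, the products $A_k\psi_k$ converge strongly in $L^2$. The densities $\langle\psi_k,S_j\psi_k\rangle_j$ also converge strongly in $L^2$.

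It follows that the currents, which are bounded in $L^{3/2}$, converge weakly. This gives the limiting wave equation. Also, $V\psi_k$ converges weakly in $L^2$ by Hardy's inequality. Therefore every term of the energy converges, except possibly

$$\sum_j\kappa_j\|\nabla_j\psi\|_2^2+\tfrac12\|\nabla_{t,x}A\|_2^2 .$$

This is the square of a Hilbert norm of $(\nabla\psi,\nabla_{t,x}A)$, which gives the remaining assertions. ∎

### 7.2. Existence: Theorem 1(1) and (5)

The system (MP$_{n,m}$) is an ordinary differential equation in a Hilbert space of band-limited functions, with a continuous polynomial vector field. It conserves $\|\psi\|_2$ and $E$.

Fix $n$. Then $\|B\|_\infty\le C_n\|B\|_2$, so the spin terms are controlled by a small multiple of $\|B\|_2^2$ plus a constant. By the diamagnetic and Hardy inequalities, $V$ is controlled by a small multiple of the magnetic kinetic energy plus a constant. Thus the solutions with truncated data are global, and they are bounded in $X$ on compact time intervals, uniformly in $m$.

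Lemma 7.1 gives a solution $\Phi_n$ of (MP$_n$) on $[-1,1]$. Its data are $(\psi_0,\Gamma_nA(0),\Gamma_n\partial_tA(0))$, and $E(\Phi_n(t))\le E(\Phi_n(0))$.

Let $\|\Phi_0\|_X\le\rho_0$. The function $t\mapsto\|\nabla_{t,x}A_n(t)\|_2$ is continuous. As long as it exceeds its initial value by at most $1$, we have $\|A_n\|_{H^1}\le C(\rho_0)$. The energy inequality and (2.1) then give $\|\Phi_n\|_X\le\rho(\rho_0)$. By (5.9) and continuity, these bounds persist for $|t|\le T(\rho_0)$, uniformly in $n$.

A second application of Lemma 7.1 gives a solution of (MP) with

$$\|\Phi(t)\|_X\le\rho(\rho_0),\qquad E(\Phi(t))\le E(\Phi_0)\qquad(|t|\le T(\rho_0)).\tag{7.1}$$

This proves (1).

Now take any finite-energy solution on a compact interval. By uniqueness, (7.1) applies with any initial time. It gives both $E(\Phi(t))\le E(\Phi(s))$ and the reverse inequality when $|t-s|$ is small. So $E$ is conserved.

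If $\|\nabla_{t,x}A\|_2$ is bounded on a bounded time interval, then so is $\|A\|_{H^1}$. By (2.1) and conservation of energy, so is $\|\Phi\|_X$. The solution then extends by (1). This proves (5).

### 7.3. Continuity: Theorem 1(3)

Let $\Phi_k(0)\to\Phi(0)$ in $X$, and work on the common interval provided by (7.1). By uniqueness, every limit in Lemma 7.1 equals $\Phi$. By conservation of energy, $E(\Phi_k(t_k))\to E(\Phi(t))$ whenever $t_k\to t$.

So $\psi_k(t_k)$ converges strongly in $H^1$, and $\nabla_{t,x}A_k(t_k)$ converges strongly in $L^2$. Integrating $\partial_tA_k$ in time and using dominated convergence, we see that $A_k(t_k)$ converges in $L^2$ as well. Thus $\Phi_k(t_k)\to\Phi(t)$ in $X$.

Taking $\Phi_k=\Phi$ gives continuity in time. The general case then gives uniform convergence. Finitely many repetitions cover any compact interval on which $\Phi$ exists.

### 7.4. Regularity: Theorem 1(4)

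We apply the Lipschitz estimate to time translates, on a compact subinterval of the lifespan. If $\psi(t)\in H^2$, differentiating $\|\psi(s)-\psi(t)\|_2^2$ in $s$ gives

$$\|\psi(t+h)-\psi(t)\|_2\le\int_t^{t+h}\|H(A(s))\psi(t)\|_2\,ds.\tag{7.2}$$

We have $J\in L^\infty L^{3/2}\subset L^\infty H^{-1/2}$. So for $\Phi_0\in X_+$, Duhamel's formula for $A$ and (7.2) give $\|\Phi(h)-\Phi(0)\|_{X_-}\lesssim h$. By part (2),

$$\|\Phi(t+h)-\Phi(t)\|_{X_-}\lesssim h.$$

Hence $H(A(t))\psi(t)$ is bounded in $L^2$, and $\psi(t)$ is bounded in $H^2$. The Sobolev inequalities now give $J\in L^\infty H^1$. Therefore $(A,\partial_tA)$ is continuous in $H^{3/2}\times H^{1/2}$.

It remains to show that $\psi$ is continuous in $H^2$. Put $\omega_h(t)=h^{-1}\|\psi(t+h)-\psi(t)\|_2$. Proposition 6.2, applied to $\Phi(\cdot+h)$ and $\Phi$ on a short interval $[s,t]$, gives

$$|\omega_h(t)^2-\omega_h(s)^2|\lesssim|t-s|^\gamma,$$

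uniformly in $h$.

For every $t$, we have $\omega_h(t)\to\|H(A(t))\psi(t)\|_2$ as $h\downarrow0$. The upper bound comes from (7.2). The lower bound comes from weak convergence of the difference quotients.

So $H(A)\psi$ is weakly continuous in $L^2$ and has continuous norm. It is therefore strongly continuous. By (2.1) and the continuity of $H(A(t)):H^2\to L^2$, the function $\psi$ is continuous in $H^2$. This completes the proof of Theorem 1. ∎

### 7.5. Proof of Theorem 2

Under (S), the conservation laws and the preservation of symmetry give

$$(1-\eta)\|B(t)\|_2^2+\|\partial_tA(t)\|_2^2\le2E(\Phi_0)+C.$$

Since $\|B\|_2=\|\nabla A\|_2$, Theorem 1(5) shows that the solution is global. It remains to verify (S) in the four cases.

In case (a), the diamagnetic and Hardy inequalities bound $H(A)$ below, uniformly in $A$. In case (b),

$$H(A)=\sum_j\kappa_j\big[\boldsymbol\sigma_j\cdot(-i\nabla_j-q_jA(x_j))\big]^2+V\ge0.$$

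In cases (c) and (d), the static energy in atomic units is

$$\sum_j\|\boldsymbol\sigma_j\cdot(-i\nabla_j+A(x_j))\psi\|_2^2+(\psi,V\psi)+\frac1{8\pi\alpha^2}\|B\|_2^2,$$

up to the constant repulsion between the nuclei. Multiplying the field energy by $\eta$ amounts to replacing $\alpha$ by $\alpha/\sqrt\eta$.

Lieb, Loss and Solovej [LLS, Theorem 1 and the remark following it] proved that this functional is bounded below on normalized antisymmetric states if $\alpha\le0.06$, all nuclear charges lie in $[0,Z]$, and $Z\alpha^2\le0.041$. Fröhlich, Lieb and Loss [FLL] proved that for one electron and one nucleus it is bounded below if $Z<Z_c$, where $Z_c$ is a constant multiple of $\alpha^{-2}$.

The hypotheses in (c) and (d) are strict inequalities. They therefore still hold for $\alpha/\sqrt\eta$ when $\eta<1$ is close to $1$. This proves (S). ∎

## References

[BT] I. Bejenaru and D. Tataru, *Global wellposedness in the energy space for the Maxwell–Schrödinger system*, Comm. Math. Phys. 288 (2009); arXiv:0712.0098.

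[FLL] J. Fröhlich, E. H. Lieb and M. Loss, *Stability of Coulomb systems with magnetic fields I. The one-electron atom*, Comm. Math. Phys. 104 (1986).

[GMM] P. Germain, N. J. Mauser and J. Möller, *Local wellposedness and global weak solutions of the Pauli–Darwin/Poisswell equations*, arXiv:2506.22333.

[GNS] Y. Guo, K. Nakamitsu and W. Strauss, *Global finite-energy solutions of the Maxwell–Schrödinger system*, Comm. Math. Phys. 170 (1995).

[KT] M. Keel and T. Tao, *Endpoint Strichartz estimates*, Amer. J. Math. 120 (1998).

[KPV] C. E. Kenig, G. Ponce and L. Vega, *Oscillatory integrals and regularity of dispersive equations*, Indiana Univ. Math. J. 40 (1991).

[K1] T. F. Kieffer, *Time global finite-energy weak solutions to the many-body Maxwell–Pauli equations*, Comm. Math. Phys. 377 (2020); arXiv:1904.06748.

[K2] T. F. Kieffer, *The Maxwell–Pauli Equations*, Ph.D. thesis, Georgia Institute of Technology, 2020; arXiv:2005.06556.

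[KoT] H. Koch and N. Tzvetkov, *On the local well-posedness of the Benjamin–Ono equation in $H^s(\mathbb R)$*, Int. Math. Res. Not. (2003).

[LLS] E. H. Lieb, M. Loss and J. P. Solovej, *Stability of matter in magnetic fields*, Phys. Rev. Lett. 75 (1995); arXiv:cond-mat/9506047.

[NW] M. Nakamura and T. Wada, *Global existence and uniqueness of solutions to the Maxwell–Schrödinger equations*, Comm. Math. Phys. 276 (2007); arXiv:math/0607039.

[P] K. Petersen, *Existence of a unique local solution to the many-body Maxwell–Schrödinger initial value problem*, arXiv:1402.3680.

[Sh] J. Shatah, *Normal forms and quadratic nonlinear Klein–Gordon equations*, Comm. Pure Appl. Math. 38 (1985).

[Ste] E. M. Stein, *Harmonic Analysis*, Princeton University Press, 1993, Chapter IX.

[Str] R. S. Strichartz, *Restrictions of Fourier transforms to quadratic surfaces and decay of solutions of wave equations*, Duke Math. J. 44 (1977).

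[Y] K. Yajima, *Existence of solutions for Schrödinger evolution equations*, Comm. Math. Phys. 110 (1987).
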